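\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\numberwithin{equation}{section}

\def\le{\leqslant} \def\ge{\geqslant}
\def\eps{\varepsilon}
\def\bF{\mathbb F} \def\bP{\mathbb P} \def\bQ{\mathbb Q}
\def\bR{\mathbb R} \def\bZ{\mathbb Z}
\def\bx{\mathbf x} \def\by{\mathbf y}
\def\cA{\mathcal A} \def\cB{\mathcal B} \def\cL{\mathcal L}
\def\cO{\mathcal O} \def\cU{\mathcal U}
\def\fb{\mathfrak b} \def\fc{\mathfrak c} \def\fl{\mathfrak l}
\def\Sha{\mathrm{Sha}} \def\Sel{\mathrm{Sel}} \def\Br{\mathrm{Br}}
\def\Pic{\mathrm{Pic}} \def\Hom{\mathrm{Hom}} \def\Nm{\mathrm{Nm}}
\def\inv{\mathrm{inv}} \def\vol{\mathrm{vol}} \def\ord{\mathrm{ord}}

\begin{document}
\title[Rational points on split cubic hypersurfaces]{Rational points on split cubic hypersurfaces}
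\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D25, 11G05, 11N32, 14G12}
\keywords{Hasse principle, diagonal cubic forms, Cassels--Tate pairing}

\begin{abstract}
We show that the Brauer--Manin obstruction is the only obstruction to the Hasse principle for smooth cubic surfaces $f(x,y)=g(u,v)$ over $\bQ$. This includes all diagonal cubic surfaces, as conjectured by Colliot-Th\'el\`ene, Kanevsky and Sansuc. We then deduce the Hasse principle for diagonal cubic forms in five or more variables. The proof combines the recent $3$-converse theorem for elliptic curves over $\bQ$ with a second descent, which is controlled by products of two primes represented by $g$.
\end{abstract}
\maketitle

\section{Introduction}
\label{intro}

Diagonal cubic equations have served for many years as a testing ground for local-to-global principles. Cassels and Guy \cite{CG1966} found that
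\[ 5x^3+12y^3+9z^3+10w^3=0 \]
violates the Hasse principle. Colliot-Th\'el\`ene, Kanevsky and Sansuc \cite{CTKS1987} computed the Brauer--Manin obstruction for diagonal cubic surfaces over $\bQ$, and conjectured that it explains every such failure. In five or more variables no failures are expected, but the circle method has not got below seven. Our aim is to settle both questions, for a somewhat wider class of forms.

Let $f$ and $g$ be binary cubic forms with rational coefficients and nonzero discriminants $\Delta_f$ and $\Delta_g$. Let $X \subset \bP^3$ be the smooth surface
\begin{equation} \label{surface} f(x,y)=g(u,v). \end{equation}

\begin{thm} \label{main}
If $X$ has an adelic point orthogonal to $\Br\, X$, then $X(\bQ) \ne \emptyset$. If $\Delta_f \Delta_g$ is not a square, then $X$ satisfies the Hasse principle.
\end{thm}

Taking $f$ and $g$ to be diagonal gives the conjecture of \cite{CTKS1987}. In higher dimensions the obstruction disappears.

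\begin{thm} \label{higher}
Let $F_1$ and $F_2$ be nonsingular rational cubic forms in disjoint sets of $s_1 \ge 2$ and $s_2 \ge 3$ variables. Then $F_1+F_2$ satisfies the Hasse principle. In particular, the Hasse principle holds for diagonal cubic forms in five or more variables.
\end{thm}

For surfaces the obstruction is rare.

\begin{cor} \label{typical}
For almost all $\mathbf a \in \bZ^4$, the equation $a_1x_1^3+\ldots+a_4x_4^3=0$ satisfies the Hasse principle.
\end{cor}

It follows, by the local computation in \cite{BBL2016}, that about $86\%$ of diagonal cubic surfaces have a rational point.

We do not assume that Tate--Shafarevich groups are finite. We rely instead on the following converse to the theorem of Gross--Zagier and Kolyvagin.

\begin{thmA}
Let $E$ be an elliptic curve over $\bQ$ with $j$-invariant $0$. If the $3^\infty$-Selmer group of $E$ has corank at most one, then $\Sha(E)[3^\infty]$ is finite.
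\end{thmA}

There is nothing to prove in corank zero. In corank one this is a special case of a theorem of OpenAI \cite[Theorem 1.1]{OA2026}, which covers all elliptic curves over $\bQ$ and all primes; see also \cite{BT2026}. It follows independently from the converse theorem of Fan and Wan \cite[Theorem 1.1]{FW2023} for CM curves, combined with Gross--Zagier and Kolyvagin. Both sources are at present preprints, and all three of our results depend on Theorem A. It is used once, in Lemma \ref{criterion}.

Let us compare these results with earlier work. Selmer \cite{Sel1953} established the Hasse principle for diagonal surfaces in which $a_1a_2/(a_3a_4)$ is a cube. Baker \cite{Bak1989} showed that diagonal cubic forms in seven variables have nontrivial zeros, Br\"udern and Wooley \cite{BW1998} treated sums of four binary cubic forms, and Hooley \cite{Hoo1988} proved the Hasse principle for nonsingular cubic forms in nine variables. Browning and Zanoli \cite{BZ2026} have shown that almost all cubic surfaces satisfy the Hasse principle, but their average is over all twenty coefficients. Certain diagonal surfaces with coefficients composed of few primes were handled by Heath-Brown \cite{HB1999}, Basile and Fisher \cite{BF2001} and Sato \cite{Sat2014}, subject to conjectures on elliptic curves.

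The closest antecedent is due to Swinnerton-Dyer \cite{SD2001}. Assuming the finiteness of $\Sha$, he proved the Hasse principle for diagonal cubic forms in five variables, and for diagonal surfaces meeting certain local criteria. His argument passes to a quadratic field, where Theorem A is not available. Colliot-Th\'el\`ene and Skorobogatov \cite{CTS2026} have recently used \cite{OA2026} to make other applications of his method unconditional, for families of Kummer and quartic del Pezzo surfaces.

Two difficulties appear if one stays over $\bQ$. First, the isogeny Selmer groups of the curves $f=tz^3$ and $g=tz^3$ may be large for every admissible $t$. We therefore control the Cassels--Tate pairing on them. Second descent was brought into Swinnerton-Dyer's method by Harpaz \cite{Har2019}, and the variation of this pairing under cubic twists has been studied by Koymans and Smith \cite{KS2024} and by Wu and Zhu \cite{WZ2026}. Second, the two curves may be forced to have opposite root numbers. We avoid this by taking $t=g(u,v)$, so that the second curve has a point from the outset. This requires values of $g$ whose prime factors satisfy nonabelian splitting conditions. The prime values found by Heath-Brown and Moroz \cite{HB2001, HBM2004} do not come with such conditions, but products of two primes suffice, and we obtain these by averaging over a family of planes.

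The averaging argument occupies \S \ref{primes}. In \S \ref{descent} we set up the descent and adjust the Selmer groups by means of auxiliary primes. In \S \ref{pairing} we study the Cassels--Tate pairing, and relate one of its values to the Brauer--Manin obstruction. The theorems and the corollary are proved in \S \ref{finish}.

Throughout, $p$, $q$ and $\ell$ denote primes, except that $q$ is an arbitrary positive integer in \S \ref{primes}. We write $\omega$ for a primitive cube root of unity, $G_K$ for the absolute Galois group of a field $K$, and $\partial$ for the coboundary of a continuous cochain. The real place contributes nothing to the cohomology of modules of odd order, and will usually be ignored. Implied constants may depend on any data fixed before the large parameter $B$ is chosen. \emph{Almost all} refers to natural density in expanding cubes.

\section{Products of two primes}
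\label{primes}

Let $K=\bQ(\theta)$ be a cubic field with ring of integers $\cO$, and let $L/K$ be a finite Galois extension with group $\Gamma$. Fix a linear form $T:K \to \bQ$ with kernel $\bQ+\bQ\theta$, and put
\[ \fc=\{\alpha \in K: T(\alpha\cO) \subseteq \bZ\}. \]
Let $S$ be a finite set of primes containing $2$, $3$, the primes ramified in $L$, the primes below the prime factors of $\fc$, and the primes below a set of prime ideals generating the class group of $K$. For $\xi \in K^\times$, let $(\xi)_S$ be the part of the ideal $(\xi)$ coprime to $S$, and let $[\xi] \in \Gamma^{\mathrm{ab}}$ be its Artin symbol.

\begin{prop} \label{twoprimes}
Let $\xi_0=u_0-\theta v_0 \ne 0$ with $u_0,v_0 \in \bQ$. Let $\sigma_1,\sigma_2 \in \Gamma$ be such that $\sigma_1\sigma_2$ has image $[\xi_0]$ in $\Gamma^{\mathrm{ab}}$. Then there exist $u,v \in \bQ$, with $(u:v)$ arbitrarily close to $(u_0:v_0)$ in $\bP^1(\bQ_p)$ for all $p \in S$, such that
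\[ (u-\theta v)_S=\fl_1\fl_2. \]
Here $\fl_1$ and $\fl_2$ are primes of degree one and of distinct norms, and the Frobenius class of $\fl_i$ contains $\sigma_i$.
\end{prop}

We first record Mitsui's prime number theorem \cite{Mit1956} with a Chebotarev condition. The proof follows the usual lines, for which see also \cite{Kai2022}. Let $\fb \in \{\cO,\fc\}$. Let $\beta_0 \in K^\times$ lie in $\fb \otimes \bZ_p$ for all $p \in S$, and let $\sigma \in \Gamma$ have image $[\beta_0]$. Let $m_0$ be a high power of $\prod_{p \in S}p$, and let $\cB \subset (K \otimes \bR)^\times$ be a closed ball centred at $\beta_0$. For $\beta \in \fb$, put $\Lambda(\beta)=\log \Nm\,\fl$ if $\beta \equiv \beta_0 \bmod m_0$ and $(\beta)_S=\fl$ is a prime of degree one with Frobenius class containing $\sigma$. Put $\Lambda(\beta)=0$ otherwise. For $p \notin S$, let $\rho_p$ be the proportion of units in $\cO/p\cO$, and let $u_p$ be $\rho_p^{-1}$ times their indicator function. Note that $1-\rho_p \le 3/p$.

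\begin{lemma} \label{Mitsui}
There exists $c>0$ such that, for any fixed $D>0$,
\begin{equation} \label{SW}
\sum_{\substack{\beta \in \Omega \\ \beta \equiv r \bmod m}} \Lambda(\beta)
= \frac{c\,\vol(\Omega)}{m^3} \prod_{p \mid m,\ p \notin S} u_p(r)+O\bigl(B^3(\log B)^{-D}\bigr).
\end{equation}
This holds uniformly for convex sets $\Omega \subseteq B\cB$, multiples $m \le (\log B)^D$ of $m_0$, and $r \equiv \beta_0 \bmod m_0$.
\end{lemma}

\begin{proof}
If some $u_p(r)$ vanishes then so does the sum, since $\Nm\,\fl \asymp B^3$. Assume otherwise. As $\Lambda \ll \log B$, we may replace the indicator function of $\Omega$ by a smooth majorant or minorant $F$, with transition width $B(\log B)^{-D-1}$. Let $Y$ be the set of finite id\`eles which are congruent to $r$ modulo $m\fb$ at the primes dividing $m$, and are units elsewhere. This is a coset of an open subgroup $\cU \le \widehat\cO^\times$ of index $O(m^3)$. Put $\Phi=F \otimes 1_Y$, and let $\varpi_\fl$ be a uniformising id\`ele at $\fl$. The smoothed sum is
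\[ \sum_{\fl} \log \Nm\,\fl \sum_{\beta \in K^\times}\Phi(\beta\varpi_\fl^{-1}), \]
where $\fl \nmid m$ runs over the primes of degree one in the class of $\sigma$. Fourier expansion on the norm one id\`ele class group turns this into a constant multiple of
\begin{equation} \label{expanded}
\sum_\psi \sum_\fl \Phi_\psi(\Nm\,\fl)\,\overline{\psi(\fl)}\log \Nm\,\fl,
\qquad \Phi_\psi(x)=\int_{|y|=1}\Phi(x^{1/3}y)\overline{\psi(y)}\,\mathrm d^\times y.
\end{equation}
Here $\psi$ runs over the Hecke characters trivial on $\cU$ and on the diagonal copy of $\bR_{>0}$. The function $\Phi_\psi$ is supported on $x \asymp B^3$. Integration by parts allows us to discard those $\psi$ whose archimedean parameters exceed a suitable power of $\log B$. There remain $(\log B)^{O(1)}$ characters, and for these $\Phi_\psi$ has supremum and variation $(\log B)^{O(1)}$.

Let $K'$ be the fixed field of $\sigma$. By Deuring's reduction, the sum of $\overline{\psi(\fl)}\log\Nm\,\fl$ over $\Nm\,\fl \le x$ is, up to $O(x^{2/3})$, a fixed linear combination of the corresponding sums over all primes of $K'$ for the characters $\chi \cdot (\overline\psi \circ \Nm_{K'/K})$. Here $\chi$ runs over the characters of $\mathrm{Gal}(L/K')$. For a nontrivial Hecke character, trivial on $\bR_{>0}$, with conductor and archimedean parameters $(\log x)^{O(1)}$, such a sum is $O(x(\log x)^{-D'})$ for every $D'$. This is the Siegel--Walfisz theorem for Hecke characters \cite{Mit1956}; see also \cite[Chapter 5]{IK2004}.

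A trivial character occurs precisely when $\psi$ kills the norms from $L$, that is, when $\psi$ is a character of $\Gamma^{\mathrm{ab}}$. In that case $\overline{\psi(\fl)}=\overline{\psi(\sigma)}$. Moreover $\psi$ takes the constant value $\psi([\beta_0])^{-1}=\overline{\psi(\sigma)}$ on the support of $\Phi$, so $\Phi_\psi=\psi(\sigma)\Phi_1$. All these characters thus contribute equally to \eqref{expanded}. Each gives a fixed positive multiple of $\vol(Y)\int F$, and $\vol(Y)$ is a fixed multiple of $m^{-3}\prod_{p \mid m,\, p \notin S}\rho_p^{-1}$.
\end{proof}

We turn to Proposition \ref{twoprimes}. By our hypothesis on the class group, there is a nonzero $\beta_0 \in \cO$ such that $[\beta_0]$ is the image of $\sigma_2$. Let $\alpha_0$ be $\xi_0/\beta_0$, multiplied by a rational $S$-unit so as to be primitive in $\fc \otimes \bZ_p$ for all $p \in S$. Then $[\alpha_0]$ is the image of $\sigma_1$. Using dual bases, identify $\fc$ and $\cO$ with $\bZ^3$, so that $T(\alpha\beta)$ becomes the scalar product $\alpha \cdot \beta$. Note that $\alpha_0 \cdot \beta_0=0$. Choose the ball $\cB$ about $\beta_0$, and then a ball $\cA$ about $\alpha_0$ so small that every plane $\alpha^\perp$ with $\alpha \in \cA$ meets $\cB$ in a disc of radius $\gg 1$.

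Let $J \ge 2$ be a large constant, and put
\[ z=(\log B)^8, \qquad H=z^J, \qquad A=B^2/H. \]
From now on $\Lambda$ and $c$ refer to $(\cO,\beta_0,\sigma_2)$. Define
\[ \Lambda^\sharp(\beta)=c \prod_{p \le z,\ p \notin S}u_p(\beta) \]
if $\beta \equiv \beta_0 \bmod m_0$, and $\Lambda^\sharp(\beta)=0$ otherwise. The fundamental lemma of sieve theory \cite[Lemma 6.3]{IK2004}, with level $B^{1/10}$, shows that $\Lambda^\sharp$ satisfies \eqref{SW} with the product restricted to $p \le z$. Let $w=\Lambda-\Lambda^\sharp$ on $B\cB$, and $w=0$ elsewhere, so that $w \ll \log B$. The next lemma is a variant of the Type II estimate in \cite{HB2001}, in a range where only small moduli occur.

\begin{lemma} \label{variance}
Let $A' \asymp A$. Summing over primitive $\alpha \in \bZ^3$ with $|\alpha| \le A'$, we have
\[ \sum_\alpha \Bigl(\sum_{\alpha \cdot \beta=0}w(\beta)\Bigr)^2 \ll A^3H^2(\log B)^{-6}. \]
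\end{lemma}

\begin{proof}
For primitive $b \in \bZ^3$ the lattice $b^\perp$ has covolume $|b|$. It therefore has $O(R^2/|b|)$ points of length at most $R$, provided that it has two independent vectors of length $O(R)$. This proviso holds if $|b| \ll R$.

Expand the square as a sum over $\beta$ and $\beta'$. The parallel pairs contribute
\[ \ll (\log B)^2\sum_{|b| \ll B}(B/|b|)^2A^2/|b| \ll A^3H(\log B)^3. \]
For any other pair, let $n$ be the greatest common divisor of the coordinates of $\beta \times \beta'$. The number of $\alpha$ orthogonal to both vectors is twice
\begin{equation} \label{Mobius}
1_{|\beta \times \beta'| \le A'n}=\sum_{m \mid n}\sum_{q \mid m}\mu(m/q)\,1_{|\beta \times \beta'| \le A'q}.
\end{equation}
The number of nonparallel pairs with $n \ge n_0$ is
\[ \ll \sum_{0<|\alpha| \ll B^2/n_0}(B^2/|\alpha|)^2 \ll B^6/n_0. \]
The sum in \eqref{Mobius} has $O(n^{1/2})$ terms, so restricting it to $m \le H^4$ costs
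\[ O(B^6H^{-2}(\log B)^2)=O(A^3H(\log B)^2). \]
We may now reinstate the $O(B^3)$ parallel pairs, at negligible cost. It remains to bound, for $q \mid m \le H^4$, the sum
\[ \Sigma(m,q)=\sum_{\substack{m \mid \beta \times \beta' \\ |\beta \times \beta'| \le A'q}}w(\beta)w(\beta'). \]

For fixed $\beta$, the vector $\beta'$ lies in a convex subset of $B\cB$ of volume $O(B^3\min(1,m^2/H^2))$. Split $\beta'$ into classes $r$ modulo $m_0m$, and apply \eqref{SW} and its analogue for $\Lambda^\sharp$. The difference between the two products is
\[ \ll \vartheta(r):=m^\eps\sum_{p \mid m,\ p>z}\bigl(p^{-1}+1_{u_p(r)=0}\bigr). \]
Write $(r,m)$ for the greatest common divisor of $m$ and the coordinates of $r$. There are $O(B^3(r,m)^2/m^2)$ vectors $\beta \in B\cB$ with $m \mid \beta \times r$. For a prime power $p^j$, the mean of $(r,p^j)^2$ over $r$ is at most $\sum_{i \ge 0}p^{-i} \le 2$. For $p \notin S$ its mean against $1_{u_p(r)=0}$ is $O(1/p)$. By the Chinese remainder theorem, the mean of $(r,m)^2\vartheta(r)$ is thus $O(m^{2\eps}/z)$. Hence, for any fixed $D$,
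\[ \Sigma(m,q) \ll B^6z^{-1}m^{2\eps}\min(m^{-2},H^{-2})\log B+B^6(\log B)^{-D}. \]
Summing over $q$ and $m$ gives $O(A^3H^{2+3\eps}z^{-1}\log B)$. We finish by taking $\eps=1/(24J)$.
\end{proof}

Call $\alpha \in \fc \cap A\cA$ \emph{admissible} if $\alpha \equiv \alpha_0 \bmod m_0$ and $(\alpha)_S$ is a prime of degree one in the class of $\sigma_1$. By Lemma \ref{Mitsui} there are $\gg A^3/\log B$ admissible $\alpha$, and they are all primitive. Discard those for which the second minimum of the lattice $\alpha^\perp$ exceeds $BH^{-1/4}$. Each of these is orthogonal to a primitive vector $b$ with $|b| \ll BH^{-3/4}$, so their number is
\[ \ll \sum_{0<|b| \ll BH^{-3/4}}A^2/|b| \ll A^3H^{-1/2}. \]

For the remaining $\alpha$, we claim that
\begin{equation} \label{model}
\sum_{\beta \in B\cB,\ \alpha \cdot \beta=0}\Lambda^\sharp(\beta) \gg H(\log z)^{-3}.
\end{equation}
Since $\alpha$ is primitive and $m_0 \mid \alpha \cdot \beta_0$, the congruence $\beta \equiv \beta_0 \bmod m_0$ defines a coset of $m_0\alpha^\perp$ in $\alpha^\perp$. If $p \le z$ and $p \notin S$, then $\alpha$ is a unit modulo $p$, and multiplication by $\alpha$ carries $\alpha^\perp/p\alpha^\perp$ onto the kernel of $T$ modulo $p$. This plane contains $1$, so the non-units lie on at most three lines, and have density at most $3/p<1$. Any coset of $nm_0\alpha^\perp$ has $H_\alpha n^{-2}+O(H^{3/4})$ points in $B\cB$, where $H_\alpha \asymp H$ is independent of $n$. The fundamental lemma with level $H^{1/20}$ has total remainder $O(H^{9/10})$, and yields \eqref{model} once $J$ is large enough.

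By Lemma \ref{variance} and \eqref{model}, all but $O(A^3(\log B)^{-5})$ admissible $\alpha$ are orthogonal to some $\beta \in B\cB$ with $\Lambda(\beta)>0$. Choose such a pair. Then $T(\alpha\beta)=0$, so $\alpha\beta=u-\theta v$ with $u,v \in \bQ$. The two primes have norms $\asymp A^3$ and $\asymp B^3$, so these are distinct. Finally, $\alpha\beta$ is close to $\alpha_0\beta_0 \in \bQ^\times\xi_0$ at the primes of $S$, as $m_0$ may be taken arbitrarily divisible. This proves Proposition \ref{twoprimes}.

\section{Descent}
\label{descent}

In proving Theorem \ref{main}, we may assume that $X$ is everywhere locally soluble, and that $f$ and $g$ have integer coefficients. We may also assume that they are irreducible, for otherwise $X$ has an obvious rational point. Label the roots of each form by $\bF_3$. Let $\cL_{ij} \subset X$ be the line joining the $i$th root of $f$ on $u=v=0$ to the $j$th root of $g$ on $x=y=0$. Some degenerate cases are classical.

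\begin{lemma} \label{degenerate}
Suppose that $f$ and $g$ define isomorphic cubic fields, or that $\Delta_g/\Delta_f$ lies in $\bQ^{\times 6}$ or $-27\,\bQ^{\times 6}$. Then $X(\bQ) \ne \emptyset$.
\end{lemma}

\begin{proof}
It suffices to find a Galois-stable set of three or six disjoint lines. Contracting them gives a del Pezzo surface of degree six or a Severi--Brauer surface, and these satisfy the Hasse principle \cite[Chapter IV]{Man1986}. If the fields are isomorphic, take the lines $\cL_{ii}$ for a suitable labelling.

Over $\overline\bQ$, the stabiliser of $f$ in $\mathrm{GL}_2$ is conjugate to the group of $18$ monomial matrices with nonzero entries in $\mu_3$. Hence each root $\delta$ of $\delta^6=\Delta_g/\Delta_f$ is the determinant of exactly three matrices $P$ with $f \circ P=g$. The graph of each $P$ is a line on $X$, and two such lines meet only if $P^{-1}P'$ has eigenvalue $1$. For $P \ne P'$ this forces $\det(P^{-1}P') \in \{-1,\omega,\omega^2\}$. If some $\delta$ is rational, take its three lines. If $\Delta_g/\Delta_f=-27c^6$, take the six lines with $\delta=c(1-\omega)$ or $\delta=c(1-\omega^2)$. The ratio of these two numbers is a primitive sixth root of unity.
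\end{proof}

We exclude these cases from now on. For $t \ne 0$, consider the plane cubic
\[ C_t: \quad f(x,y)=tz^3. \]
If $t=g(u,v)$ then $(x:y:z) \mapsto (x:y:zu:zv)$ identifies $C_t$ with a plane section of $X$. The Jacobian $E_t$ of $C_t$ is $y^2=x^3+16\Delta_ft^2$. The three points $O_i \in C_t$ with $z=0$ are collinear flexes. Their differences form the kernel $M \subset E_t$ of $\omega-1$, a group of order three on which $G_\bQ$ acts through the quadratic character of $\Delta_f$. The $O_i$ form an $M$-torsor, whose class $d \in H^1(\bQ,M)$ is nonzero and maps to the class of $C_t$.

The curve $E_t'=E_t/M$ is $y^2=x^3-432\Delta_ft^2$. The Weil pairing identifies the kernel of the dual isogeny with $M^*=\Hom(M,\mu_3)$. The letter $N$ will denote either $M$ or $M^*$, and $E_t^N$ will denote whichever of $E_t$ and $E_t'$ contains $N$. Choose a linear splitting of
\[ 0 \to N \to E_1^N[3] \to N^* \to 0. \]
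The curve $E_t^N$ is the twist of $E_1^N$ by the Kummer cocycle $\kappa_t$ of a cube root of $t$. The automorphisms $\zeta \in \mu_3$ act trivially on $N$ and $N^*$, and $\zeta \mapsto \zeta-1$ identifies $\mu_3$ with $\Hom(N^*,N)$. With a suitable choice of sign, the extension $E_t^N[3]$ is therefore given by the $\mu_3$-valued cocycle
\begin{equation} \label{extension} \nu_{t,N}=\nu_{1,N}+\kappa_t. \end{equation}

Let $W_p(N,t) \subseteq H^1(\bQ_p,N)$ be the Kummer image of $E_t^{N^*}(\bQ_p)$, and let $\Sel_t(N)$ be the associated Selmer group. The subspace $W_p(N,t)$ depends only on $t$ modulo cubes, and its annihilator is $W_p(N^*,t)$. We have $d \in W_p(M,t)$ if and only if $C_t(\bQ_p) \ne \emptyset$. If $p \nmid 6\Delta_f$ and $3 \mid \ord_p t$, then $C_t$ has good reduction, so $C_t(\bQ_p) \ne \emptyset$ and $W_p(N,t)$ is the unramified subgroup. Let $T_t(N) \subseteq \Sel_t(N)$ be the Kummer image of $H^0(\bQ,N^*)$. It is spanned by $\nu_{t,N}$ if $N \cong \mu_3$, and is zero otherwise.

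\begin{lemma} \label{local}
If $p \nmid 6\Delta_f$ and $3 \nmid \ord_p t$, then $W_p(N,t)=\nu_{t,N} \cup H^0(\bQ_p,N^*)$. This space has the same dimension as $H^0(\bQ_p,N^*)$, and contains no nonzero unramified class.
\end{lemma}

\begin{proof}
The right hand side is the Kummer image of $H^0(\bQ_p,N^*)$. By \eqref{extension}, the class $\nu_{t,N}$ is ramified, so every nonzero element of $H^0(\bQ_p,N^*)$ has ramified image. The same holds with $N$ and $N^*$ interchanged. Since
\[ \dim H^1(\bQ_p,N)=\dim H^0(\bQ_p,N)+\dim H^0(\bQ_p,N^*), \]
local duality forces equality.
\end{proof}

Put $k=\bQ(\omega,\sqrt{\Delta_f})$ and $K=\bQ(\theta)$, where $g(\theta,1)=0$. Restriction to $k$ is injective on the cohomology of $M$, $M^*$, $\mu_3$ and $\bZ/3$. It turns one-dimensional classes into homomorphisms $G_k \to \bF_3$, and classes from non-isomorphic modules lie in different eigenspaces for $\mathrm{Gal}(k/\bQ)$. Since each module becomes $\mu_3$ over $k$, a two-dimensional class which vanishes locally everywhere is zero.

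We call $(f,g)$ \emph{resonant} if, for some $r \in \bQ^\times$, we have
\[ \Delta_g=r^2\Delta_f \qquad \text{or} \qquad \Delta_g=-27r^2\Delta_f. \]
Put $N_g=M$ in the first case and $N_g=M^*$ in the second. The Jacobian of $g=tz^3$ is then $E_{rt}^{N_g}$. The roots of $g$ define a nonzero class $e \in H^1(\bQ,N_g)$, represented by a cocycle vanishing on $G_K$. If $t$ is a value of $g$ over $\bQ$ or $\bQ_p$, then $e$ lies in the Kummer image, over that field, for the parameter $rt$. Having excluded the cases of Lemma \ref{degenerate}, we know that $r$ is not a cube, and that $d$ and $e$ are independent if $N_g=M$. We may further assume that
\begin{equation} \label{independent} \kappa_r \text{ and } e \text{ are linearly independent on } G_k. \end{equation}
Indeed, if this fails then $N_g \cong \mu_3$ and $\kappa_r=\pm e$. If it still fails after interchanging $f$ and $g$, then $M \cong \mu_3$ and $\kappa_r=\pm d$, so the two cubic fields are isomorphic. Conditions involving $e$ are to be ignored when $(f,g)$ is not resonant.

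\begin{lemma} \label{freedom}
Let $V \subset H^1(\bQ,M)$ and $V^* \subset H^1(\bQ,M^*)$ be finite-dimensional. Any pair of linear forms on $V$ and $V^*$, vanishing at $e$ if it lies in one of these spaces, is given by evaluation at some $\tau \in G_{Kk}$.
\end{lemma}

\begin{proof}
The space $V \oplus V^*$ embeds in $\Hom(G_k,\bF_3)$. A nonzero homomorphism vanishing on $G_{Kk}$ exists only if $Kk/k$ is cyclic. It is then unique up to sign, and lies in the eigenspace for the quadratic character of $\Delta_g$. It can lie in $V \oplus V^*$ only if $(f,g)$ is resonant, in which case it is $\pm e$.
\end{proof}

Write $\{M,M^*\}=\{N_0,N_1\}$, where $N_0 \cong \mu_3$ if either module is isomorphic to $\mu_3$. Thus either $N_1 \cong \bZ/3$, or else $k$ is biquadratic and both modules are nontrivial. Call an element of $G_\bQ$ \emph{inert} if it acts nontrivially on $N_0$ and trivially on $N_1$. Since $[K:\bQ]$ is odd, $G_K$ contains an inert element. Let $\sigma_0$ be the cube of one. Then $\sigma_0$ is inert, fixes a root of $f$ and a root of $g$, and is killed by every cocycle with values in $N_1$. If $p \nmid 6\Delta_f$ has inert Frobenius and $3 \nmid \ord_p t$, then Lemma \ref{local} gives
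\begin{equation} \label{inert} W_p(N_0,t)=H^1(\bQ_p,N_0), \qquad W_p(N_1,t)=0. \end{equation}

A \emph{datum} consists of a finite set $S$ of primes, containing those dividing $6\Delta_f\Delta_g\,g(1,0)$, and for each $p \in S$ a pair $(u_p,v_p) \in \bQ_p^2$ such that
\[ t_p=g(u_p,v_p) \ne 0, \qquad C_{t_p}(\bQ_p) \ne \emptyset. \]
Data exist, because $X(\bQ_p)$ is Zariski dense in $X$. Let $Z(N) \subset H^1(\bQ,N)$ be the finite group of classes unramified outside $S$, and put
\[ R(N)=\{x \in Z(N): x \in W_p(N,t_p) \text{ for all } p \in S\}. \]
Then $d \in R(M)$. We may add any prime $p$ to $S$ by taking $t_p$ to be a unit, and this leaves $R(M)$ and $R(M^*)$ unchanged. We refer to this as \emph{padding}.

We use Poitou--Tate duality in the following form \cite[Theorem 2.3.4]{MR2004}. Impose local conditions on $N$ at $S$, and their annihilators on $N^*$. Let $S'$ be a finite set of primes disjoint from $S$. Consider the classes for $N$ which satisfy the conditions and are unramified outside $S \cup S'$. Their image in $\bigoplus_{p \in S'}H^1(\bQ_p,N)/H^1_{\mathrm{ur}}$ is the annihilator of the classes in $Z(N^*)$ satisfying the dual conditions.

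\begin{lemma} \label{moves}
Let $p \notin S$ be a prime modulo which $f$ and $g$ have roots.
\begin{enumerate}
\item[(i)] Suppose that $p$ splits completely in $k$, and that all classes in $Z(M)$ and $Z(M^*)$ vanish at $p$. Then the datum extends to $p$ in such a way that each $R(N)$ is replaced by $R(N) \oplus \langle y_N \rangle$, where $y_N$ is ramified at $p$ and vanishes at the primes of $S$.
\item[(ii)] Suppose that $p$ has inert Frobenius, and that all classes in $Z(N_1)$ vanish at $p$. Then the datum extends to $p$ in such a way that $R(N_0)$ gains one dimension and $R(N_1)$ is unchanged.
\end{enumerate}
There are infinitely many primes of each kind.
\end{lemma}

\begin{proof}
By Hensel's lemma, $f$ and $g$ take every value over $\bQ_p$, so $t_p$ is at our disposal. If all classes in $Z(N^*)$ vanish at $p$, then duality provides a class $y_N$ which is ramified at $p$, vanishes on $S$, and is unramified elsewhere. Indeed, $H^1(\bQ_p,N)/H^1_{\mathrm{ur}}$ is one-dimensional for both modules in case (i), and for $N_0$ in case (ii). Part (ii) now follows from \eqref{inert}, on taking $t_p=p$.

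In case (i), as $t_p$ runs over the three cube classes of valuation one, $W_p(M,t_p)$ runs over the three ramified lines in $H^1(\bQ_p,M)$, by Lemma \ref{local}. Choose $t_p$ so that this line contains $y_M$. Global reciprocity shows that $y_{M^*}$ is orthogonal to $y_M$ at $p$, so $y_{M^*} \in W_p(M^*,t_p)$. The old classes vanish at $p$, and so survive. Any new class differs from one of them by a multiple of $y_N$.

For the last assertion, apply Chebotarev's theorem to the identity and to $\sigma_0$.
\end{proof}

\section{The Cassels--Tate pairing}
\label{pairing}

Let $\langle \cdot,\cdot \rangle_t$ be the alternating form on $\Sel_t(N)$ induced by the Cassels--Tate pairing on $\Sha(E_t^N)$. We refer to \cite[\S I.6]{Mil2006} and \cite{PS1999} for its standard properties. The subspace $T_t(N)$ lies in the radical. Our goal is to reach the following situation.

\begin{lemma} \label{criterion}
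Suppose that $\Sel_t(N)=V_N \oplus T_t(N)$ for both $N$, with $d \in V_M$. Suppose that the pairing on $V_M$ has radical $\langle d \rangle$, and that the pairing on $V_{M^*}$ is nondegenerate. Then $C_t(\bQ) \ne \emptyset$.
\end{lemma}

\begin{proof}
Write $E=E_t$. The sequence $\Sel_t(M) \to \Sel_3(E) \to \Sel_t(M^*)$ is exact. Dual isogenies are adjoint for the Cassels--Tate pairings, so the image of the second map lies in the radical $T_t(M^*)$. This radical comes from torsion points of $E(\bQ)$, while $T_t(M)$ maps to zero in $\Sel_3(E)$. Hence $V_M$ surjects onto $\Sel_{3^\infty}(E)[3]$.

Divisible elements pair trivially with everything, so $\Sel_{3^\infty}(E)$ has corank at most one. By Theorem A the group $\Sha(E)[3^\infty]$ is finite, and so its alternating pairing is nondegenerate. The radical of the restriction to $\Sha(E)[3]$ therefore has even dimension. It is generated by the class of $C_t$, so this class is zero.
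\end{proof}

We need an explicit formula. Fix $N$, write $\nu_t=\nu_{t,N^*}$, and identify $E_t^{N^*}[3]$ with $N^* \oplus N$ by our splitting. Let $x$ and $y$ be cocycles representing classes in $\Sel_t(N)$. For each $p$, choose a local $N^*$-valued cochain $\eta_p$ such that $(\eta_p,x)$ is a cocycle in the Kummer image of $E_t^{N^*}(\bQ_p)$. Then $\partial\eta_p=-\nu_t \cup x$. Let $\epsilon$ be a global $\mu_3$-valued cochain with $\partial\epsilon=\nu_t \cup x \cup y$. Then, up to a fixed sign,
\begin{equation} \label{formula}
\langle x,y \rangle_t=\sum_p \inv_p(\eta_p \cup y+\epsilon).
\end{equation}
This is the Weil pairing definition \cite[\S 12.2]{PS1999} for multiplication by $3$, after applying the isogeny $E_t^N \to E_t^{N^*}$ to the lifts in $E_t^N[9]$. Each summand is independent of $\eta_p$, since two choices differ by an element of $W_p(N^*,t)$. A summand vanishes if $p \ne 3$ and all of its ingredients are unramified.

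The pairings with $e$ are the ones which Proposition \ref{twoprimes} cannot alter. The next two lemmas deal with them.

\begin{lemma} \label{Brauer}
Suppose that $\Delta_f\Delta_g$ is a square, and that $X$ has an adelic point orthogonal to $\Br\,X$. Then there is a datum with the following property. If $t=g(u,v)$, where $(u:v) \in \bP^1(\bQ)$ is sufficiently close to $(u_p:v_p)$ for all $p \in S$, and if $d,e \in \Sel_t(M)$, then $\langle d,e \rangle_t=0$.
\end{lemma}

\begin{proof}
Each $\sigma \in G_\bQ$ acts on the roots of $f$ and $g$ by $i \mapsto \pm i+a$ and $j \mapsto \pm j+b$, with the same sign. Up to sign, $e$ is represented by $\sigma \mapsto b(O_1-O_0)$. For $i \in \bF_3$ let $[i] \in \{-1,0,1\}$ be its representative, and put
\[ D=\sum_{i,j}[i][j]\cL_{ij} \in \Pic\,\overline X. \]
Then $\sigma D=\sum[i-a][j-b]\cL_{ij}$. Write
\[ [i-a]=[i]-[a]+3\alpha_i, \qquad [j-b]=[j]-[b]+3\beta_j, \]
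and note that $\sum_j\beta_j=[b]$. Each of the sums $\sum_i\cL_{ij}$ and $\sum_j\cL_{ij}$ is a plane section. It follows that $\sigma D-D=3c(\sigma)$, where
\[ c(\sigma)=\sum_{i,j}\alpha_i[j-b]\cL_{ij}+\sum_{i,j}[i]\beta_j\cL_{ij}. \]
As $\Pic\,\overline X$ is torsion-free, $c$ is a cocycle, and its class is killed by $3$. Since $H^3(\bQ,\overline\bQ^\times)=0$, this class comes from an element $\mathfrak A \in \Br\,X$ of $3$-power order.

On a smooth plane section $C_t$, the line $\cL_{ij}$ restricts to $O_i$. Thus $c(\sigma)$ restricts to
\[ [b](O_1-O_{-1})=-b(O_1-O_0). \]
The restriction of $\mathfrak A$ to $C_t$ therefore corresponds to the image of $\pm e$ in $H^1(\bQ,\Pic\,\overline C_t)$. If $d,e \in \Sel_t(M)$, then Manin's description of the pairing \cite[\S 6.2]{Sko2001} gives
\begin{equation} \label{Manin} \langle d,e \rangle_t=\pm\sum_p\inv_p\mathfrak A(P_p') \end{equation}
for any points $P_p' \in C_t(\bQ_p)$.

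Choose $S$ so large that $\mathfrak A$ vanishes on $X(\bQ_p)$ for $p \notin S$. Let $(P_p)$ be the given adelic point. Evaluation of $\mathfrak A$ is locally constant, so we may assume that $g \ne 0$ at each $P_p$ with $p \in S$. Take the datum given by these points. If $(u:v)$ is close enough to $(u_p:v_p)$, then $C_t(\bQ_p)$ contains a point $P_p'$ close to $P_p$. The sum in \eqref{Manin} then vanishes.
\end{proof}

We shall twice use the following calculation. Suppose that $x$ and $y$ are homomorphisms from a group to $\bF_3$, and that $\partial\gamma=x \cup y$. Then
\begin{equation} \label{commutator}
\gamma(\tau\tau'\tau^{-1}\tau'^{-1})=x(\tau')y(\tau)-x(\tau)y(\tau').
\end{equation}

\begin{lemma} \label{partner}
Suppose that $(f,g)$ is resonant, and that $e \in R(N_g)$. Then, by padding and one application of Lemma \ref{moves}(i), we can extend the datum so that $R(N_g)$ contains a class $y$ with the following property. If $t=g(u,v)$ with $u,v \in \bQ$, and $e,y \in \Sel_t(N_g)$, then $\langle e,y \rangle_t \ne 0$.
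\end{lemma}

\begin{proof}
Put $N=N_g$. For $p \in S$, the class $e$ lies in both $W_p(N,t_p)$ and $W_p(N,rt_p)$. Hence $\nu_{t_p} \cup e$ and $\nu_{rt_p} \cup e$ vanish at $p$, and so does their difference $\kappa_r \cup e$. At other primes $\kappa_r$ and $e$ are unramified. There is therefore a global $N^*$-valued cochain $\eta$ with $\partial\eta=\kappa_r \cup e$. After padding, $\eta$ factors through an extension unramified outside $S$.

By \eqref{independent} and \eqref{commutator}, there is a commutator $\sigma$ of two elements of $G_k$ with $\eta(\sigma) \ne 0$. It is killed by $\kappa_r$ and by all classes in $Z(M)$ and $Z(M^*)$, including $d$ and $e$. Choose a prime $p \notin S$ with Frobenius $\sigma$ in a finite Galois extension through which all these functions factor. Apply Lemma \ref{moves}(i) at $p$, and put $y=y_N$.

Now let $t$ be as in the statement. As $t$ is a value of $g$, there is a global cochain $\eta'$ such that $(\eta',e)$ represents the Kummer class of a rational point on $E_{rt}^{N^*}$. Choosing cube roots multiplicatively, we have $\partial(\eta'+\eta)=-\nu_t \cup e$. We may thus take $\epsilon=-(\eta'+\eta) \cup y$ in \eqref{formula}, which becomes
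\[ \langle e,y \rangle_t=\sum_q\inv_q\bigl((\eta_q-\eta'-\eta) \cup y\bigr). \]
The first factor in each cup product is a cocycle, so a term vanishes whenever $y$ is locally trivial. This covers $q \in S$. By Lemma \ref{local}, it also covers the primes $q \notin S \cup \{p\}$ with $3 \nmid \ord_q t$. At the other primes $q \ne p$, both factors are unramified.

Finally, $\kappa_r$ vanishes on the decomposition group at $p$, so we may take $\eta_p=\eta'$. The remaining term is $-\inv_p(\eta \cup y)$. This is nonzero, because $\eta$ restricts to a nonzero unramified character and $y$ is ramified.
\end{proof}

The other pairings can be moved at will. To see this, identify $N \otimes N$ with $\bZ/3$ compatibly with the pairing $\Hom(N,N^*) \otimes N \otimes N \to \mu_3$. We claim that
\begin{equation} \label{isotropic} x \cup y=0 \in H^2(\bQ,\bZ/3) \qquad (x,y \in R(N)). \end{equation}
It suffices to check this at primes $p \in S$ with $p \equiv 1 \bmod 3$, since otherwise either the classes are unramified or $H^2(\bQ_p,\bZ/3)=0$. Over such a field $\bQ_p$, the isogeny is an endomorphism of degree prime to $p$, so its kernel and cokernel on $\bQ_p$-points have the same order. Thus $W_p(N,t_p)$ has dimension at most one. The cup product is alternating, and \eqref{isotropic} follows.

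\begin{lemma} \label{variation}
Let $x$ and $y$ be cocycles representing classes in $R(N)$, and let $\partial\gamma=x \cup y$. Suppose that $x$, $y$ and $\gamma$ factor through a Galois extension $L/\bQ$ unramified outside $S$. Let $t$ be an $S$-unit times $\ell_1\ell_2$, for distinct primes $\ell_i \notin S$, and suppose that $t/t_p$ is a cube in $\bQ_p$ for all $p \in S$. Suppose that $x$ and $y$ vanish at a Frobenius element $\sigma_i \in \mathrm{Gal}(L/\bQ)$ of $\ell_i$, for $i=1,2$. Then
\[ \langle x,y \rangle_t=c \pm \tfrac13\bigl(\gamma(\sigma_1)+\gamma(\sigma_2)\bigr), \]
where $c$ and the sign are independent of $t$.
\end{lemma}

\begin{proof}
Take $\epsilon=-\nu_t \cup \gamma$ in \eqref{formula}. For $p \in S$, any two permissible values of $t$ give isomorphic curves over $\bQ_p$. The isomorphism is the identity on $N$ and $N^*$, so it changes the splitting by some $h \in \Hom(N,N^*)$. This replaces $\nu_t$ by $\nu_t+\partial h$ and $\eta_p$ by $\eta_p-h \cup x$. The local cocycle changes by $-\partial(h \cup \gamma)$, so the terms with $p \in S$ are independent of $t$.

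At $\ell_i$ we may take $\eta_{\ell_i}=0$, and $\gamma$ restricts to an unramified character. By \eqref{extension}, the term is $\pm\gamma(\sigma_i)/3$. All other terms are unramified.
\end{proof}

\section{Choosing a plane section}
\label{finish}

We are ready to prove Theorem \ref{main}. Begin with the datum of Lemma \ref{Brauer} if $\Delta_f\Delta_g$ is a square, and with any datum otherwise. If $e \in R(N_g)$, extend it as in Lemma \ref{partner}. If $e \notin R(N_g)$, then this remains true under all later extensions.

Put $h=1$ if $N_1 \cong \bZ/3$, and $h=2$ otherwise. We construct spaces $V_M$ and $V_{M^*}$ of odd and even dimension respectively. First apply Lemma \ref{moves}(i), if necessary, so that $R(N_1)$ has the required parity, and call this space $V_{N_1}$. Apply Lemma \ref{moves}(i) a further $h$ times. Then apply Lemma \ref{moves}(ii), if necessary, so that $R(N_0)$ has the required parity. At the end of this process,
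\[ V_{N_0}:=R(N_0), \qquad \dim R(N_1)/V_{N_1}=h. \]
We have $d \in V_M$. If $e \in R(N_g)$, then $V_{N_g}$ contains $e$ and the class $y$ of Lemma \ref{partner}.

Represent each class in $R(N_0)$ by the unique cocycle vanishing at $\sigma_0$. If $e \in R(N_0)$, its representative is the one vanishing on $G_K$. Choose representatives linearly for $R(N_1)$. For each $N$, fix a basis $(x_i)$ of $V_N$, and use \eqref{isotropic} to choose cochains $\gamma_{ij}$ with $\partial\gamma_{ij}=x_i \cup x_j$ for $i<j$. Let $L/\bQ$ be a finite Galois extension, containing $Kk$, through which all these cochains factor. Pad the datum so that $S$ meets the requirements of \S \ref{primes}.

By weak approximation, choose $(u_0,v_0) \in \bQ^2$ with $(u_0:v_0)$ close to $(u_p:v_p)$ for all $p \in S$. Put $\xi_0=u_0-\theta v_0$, and let $a \in G_K$ have image $[\xi_0]$. Multiplying $\xi_0$ by a prime $q \notin S$ multiplies the restriction of $a$ to $k$ by the cube of the Frobenius of $q$. We may therefore assume that $a$ is trivial on $k$.

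\begin{lemma} \label{Frobenius}
There are inert elements $\sigma_1,\sigma_2 \in G_K$ such that $\sigma_1\sigma_2$ has image $[\xi_0]$, the cocycles of $R(N_0)$ vanish at both, and
\[ \{\chi \in R(N_1): \chi(\sigma_1)=\chi(\sigma_2)=0\}=V_{N_1}. \]
\end{lemma}

\begin{proof}
Choose $h$ linear forms on $R(N_1)$ with common kernel $V_{N_1}$, and call the first one $\lambda$. By Lemma \ref{freedom}, there exists $\tau \in G_{Kk}$ inducing $\lambda$ on $R(N_1)$ and zero on $R(N_0)$. Put $\sigma_2=\sigma_0\tau$ and $\sigma_1=a\sigma_2^{-1}$.

Suppose that $h=1$, and put $t_0=g(u_0,v_0)=g(1,0)\Nm\,\xi_0$. The class $\nu_{t_0,N_0}$ spans $T_{t_0}(N_0)$, so it is orthogonal to each $\chi \in R(N_1)$ at the primes of $S$. Global reciprocity gives
\[ \chi(a)=\sum_{p \notin S}\ord_p(t_0)\,\chi(\mathrm{Frob}_p)=0. \]
Hence $\sigma_1$ induces $-\lambda$, as required.

Suppose that $h=2$. Some $\rho \in G_K$ acts nontrivially on $N_1$, and
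\[ \chi(\rho\tau'\rho^{-1}\tau'^{-1})=-2\chi(\tau')=\chi(\tau') \qquad (\tau' \in G_{Kk},\ \chi \in R(N_1)). \]
By Lemma \ref{freedom}, we can multiply $\sigma_1$ by such a commutator so that it induces the second linear form.

In either case, conjugating $\sigma_1$ by $\tau' \in G_{Kk}$ adds $2x(\tau')$ to $x(\sigma_1)$ for $x \in R(N_0)$, and has no effect on $R(N_1)$. A final appeal to Lemma \ref{freedom} makes $x(\sigma_1)=0$ for all $x \in R(N_0)$.
\end{proof}

Apply Proposition \ref{twoprimes} to these elements, and put $t=g(u,v)$. Then $t$ is an $S$-unit times $\ell_1\ell_2$, where $\ell_i=\Nm\,\fl_i$, and $t/t_p$ is a cube in $\bQ_p$ for $p \in S$. By \eqref{inert} and Lemma \ref{Frobenius}, we have $\Sel_t(N_1)=V_{N_1}$. Also $\Sel_t(N_0) \supseteq V_{N_0}$. The image of $R(N_1)$ in the cohomology at $\ell_1$ and $\ell_2$ has dimension $h$, so by duality the quotient $\Sel_t(N_0)/V_{N_0}$ has dimension $2-h$. When $h=1$, the space $T_t(N_0)$ is spanned by a class ramified at $\ell_1$. Thus, in all cases,
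\begin{equation} \label{Selmer} \Sel_t(N)=V_N \oplus T_t(N) \qquad (N=M,M^*). \end{equation}

Let $\Psi_N$ be the Cassels--Tate pairing on $V_N$ for this value of $t$. We claim that there are alternating forms $\Psi_N'$ such that $\Psi_M'$ has radical $\langle d \rangle$, such that $\Psi_{M^*}'$ is nondegenerate, and such that
\begin{equation} \label{agree} \Psi_N'(e,\cdot)=\Psi_N(e,\cdot) \qquad \text{if } N=N_g \text{ and } e \in V_N. \end{equation}
The spaces $V_M/\langle d \rangle$ and $V_{M^*}$ have even dimension, so only \eqref{agree} needs discussion. The linear form $\Psi_N(e,\cdot)$ vanishes at $e$, and is nonzero by Lemma \ref{partner}. If $N=M$ then it vanishes at $d$, by Lemma \ref{Brauer}, and $e \notin \langle d \rangle$. On a space of even dimension, any nonzero linear form vanishing at a nonzero vector $e$ arises as $\Psi'(e,\cdot)$ for some symplectic form $\Psi'$. This proves the claim.

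By \eqref{agree}, each difference $\Psi_N'-\Psi_N$ is a sum of forms $\lambda \wedge \lambda'$, where the linear forms $\lambda$ and $\lambda'$ vanish at $e$ if it lies in $V_N$. Use Lemma \ref{freedom} to realise $\lambda$ and $\lambda'$ by elements $\tau,\tau' \in G_{Kk}$ which induce zero on $V_{N^*}$. Multiplying $\sigma_1$ by their commutator preserves the conclusions of Lemma \ref{Frobenius}. By \eqref{commutator}, it changes the numbers $\gamma_{ij}(\sigma_1)$ for $V_N$ by the entries of $\pm\lambda \wedge \lambda'$, and does not change those for $V_{N^*}$.

Multiply $\sigma_1$ by the appropriate product of such commutators, and apply Proposition \ref{twoprimes} again. We obtain a new value $t=g(u,v)$, for which \eqref{Selmer} still holds. By Lemma \ref{variation}, the pairings are now $\Psi_M'$ and $\Psi_{M^*}'$. Lemma \ref{criterion} gives a rational point on $C_t$, and hence on $X$. The Brauer group was used only when $\Delta_f\Delta_g$ is a square, so both parts of Theorem \ref{main} are proved.

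\subsection*{Deduction of Theorem \ref{higher}}

We may assume that the coefficients are integers, and write the equation as $F_1(\bx)=F_2(\by)$. Suppose that it is everywhere locally soluble. We shall restrict each form to a line.

Let $S$ consist of $2$, $3$ and the primes at which $F_2$ has singular reduction. For $p \in S$, choose a $p$-adic solution with $F_1(\bx_p)=F_2(\by_p) \ne 0$. By weak approximation and scaling, there is an integer vector $\bx$ such that $F_1(\bx)/F_1(\bx_p) \in \bQ_p^{\times 3}$ for all $p \in S$. For a general integer vector $\bx'$, the form $f(x,y)=F_1(x\bx+y\bx')$ has nonzero discriminant. Let $S'$ consist of $S$ and the primes dividing $\Delta_f$. For $p \notin S$, the form $F_2$ has a nonsingular zero modulo $p$, by Hasse's bound if $s_2=3$ and by the Chevalley--Warning theorem otherwise. It therefore takes every value over $\bQ_p$. Thus, for every $p \in S'$, we may choose $\by_p$ afresh so that $F_2(\by_p)=F_1(\bx)$.

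Let $\Delta(\by,\by')$ be the discriminant of $g(u,v)=F_2(u\by+v\by')$. This polynomial has a nonsingular zero over $\overline\bQ$. Indeed, take a tangent line to a smooth plane section of $F_2=0$ at a point $\by'$ which is not a flex. Then $g=au^3+bu^2v$ with $b \ne 0$, and the differential of $\Delta$ is $-4b^3$ times that of $F_2(\by')$. Choose a large prime $q \notin S'$ which splits completely in the field of definition of this zero. By Hensel's lemma, there are $\by_q,\by_q' \in \bZ_q^{s_2}$ with $\ord_q\Delta(\by_q,\by_q')=1$.

Choose a rational vector $\by$ close to $\by_p$ for all $p \in S' \cup \{q\}$. Then choose a rational vector $\by'$ close to $\by_q'$ at $q$, and such that $F_2(\by')$ is a unit at each of the finitely many primes outside $S' \cup \{q\}$ where $F_2(\by)$ is not. For $p \in S'$, the surface \eqref{surface} has a $\bQ_p$-point, since $g(1,0)/f(1,0)$ is a cube. For $p \notin S'$, the form $g$ takes a unit value $t$; at $q$ this holds because $\ord_q\Delta_g=1$. The curve $C_t$ then has good reduction, and hence a $\bQ_p$-point. As $\ord_q(\Delta_f\Delta_g)=1$, the second part of Theorem \ref{main} gives a rational point on the surface. This is a nontrivial solution of $F_1(\bx)=F_2(\by)$.

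\subsection*{Deduction of Corollary \ref{typical}}

Suppose that the $a_i$ are nonzero, and that some prime $p>3$ divides $a_1$ exactly once and divides no other coefficient. Then there is no Brauer--Manin obstruction to the Hasse principle, by \cite[Proposition 2]{CTKS1987}, so Theorem \ref{main} shows that the Hasse principle holds. The condition at $p$ has density $p^{-1}(1-p^{-1})^4$, and the conditions at finitely many distinct primes are independent. The sum of these densities diverges, so almost all $\mathbf a$ satisfy the condition at some prime.

\begin{thebibliography}{50}

\bibitem{Bak1989}
R. C. Baker, \emph{Diagonal cubic equations, II}, Acta Arith. \textbf{53} (1989), 217--250.

\bibitem{BF2001}
C. L. Basile and T. A. Fisher, \emph{Diagonal cubic equations in four variables with prime coefficients}, Rational points on algebraic varieties, Progr. Math. \textbf{199} (2001), 1--12.

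\bibitem{BBL2016}
M. J. Bright, T. D. Browning and D. Loughran, \emph{Failures of weak approximation in families}, Compos. Math. \textbf{152} (2016), 1435--1475.

\bibitem{BZ2026}
T. D. Browning and A. Zanoli, \emph{$99.99\%$ of cubic surfaces have a rational point}, arXiv:2611.33932.

\bibitem{BW1998}
J. Br\"udern and T. D. Wooley, \emph{The addition of binary cubic forms}, Philos. Trans. Roy. Soc. London Ser. A \textbf{356} (1998), 701--737.

\bibitem{BT2026}
A. Burungale and Y. Tian, \emph{Notes on the $p$-converse to the Gross--Zagier and Kolyvagin theorem for odd $p$, as announced by OpenAI}, arXiv:2612.09147.

\bibitem{CG1966}
J. W. S. Cassels and M. J. T. Guy, \emph{On the Hasse principle for cubic surfaces}, Mathematika \textbf{13} (1966), 111--120.

\bibitem{CTKS1987}
J.-L. Colliot-Th\'el\`ene, D. Kanevsky and J.-J. Sansuc, \emph{Arithm\'etique des surfaces cubiques diagonales}, Diophantine approximation and transcendence theory, Lecture Notes in Math. \textbf{1290} (1987), 1--108.

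\bibitem{CTS2026}
J.-L. Colliot-Th\'el\`ene and A. N. Skorobogatov, \emph{Hasse principles from BSD for small Selmer corank}, arXiv:2612.02859.

\bibitem{FW2023}
Y. Fan and X. Wan, \emph{$p$-adic Waldspurger formula for non-split primes and converse of Gross--Zagier and Kolyvagin theorem}, arXiv:2304.09806.

\bibitem{Har2019}
Y. Harpaz, \emph{Second descent and rational points on Kummer varieties}, Proc. Lond. Math. Soc. (3) \textbf{118} (2019), 606--648.

\bibitem{HB1999}
D. R. Heath-Brown, \emph{The solubility of diagonal cubic Diophantine equations}, Proc. London Math. Soc. (3) \textbf{79} (1999), 241--259.

\bibitem{HB2001}
D. R. Heath-Brown, \emph{Primes represented by $x^3+2y^3$}, Acta Math. \textbf{186} (2001), 1--84.

\bibitem{HBM2004}
D. R. Heath-Brown and B. Z. Moroz, \emph{On the representation of primes by cubic polynomials in two variables}, Proc. London Math. Soc. (3) \textbf{88} (2004), 289--312.

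\bibitem{Hoo1988}
C. Hooley, \emph{On nonary cubic forms}, J. Reine Angew. Math. \textbf{386} (1988), 32--98.

\bibitem{IK2004}
H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, American Mathematical Society, Providence, 2004.

\bibitem{Kai2022}
W. Kai, \emph{Notes on Mitsui's prime number theorem with Siegel zeros}, arXiv:2209.11816.

\bibitem{KS2024}
P. Koymans and A. Smith, \emph{Sums of rational cubes and the $3$-Selmer group}, arXiv:2405.09311.

\bibitem{Man1986}
Yu. I. Manin, \emph{Cubic forms}, 2nd edition, North-Holland, Amsterdam, 1986.

\bibitem{MR2004}
B. Mazur and K. Rubin, \emph{Kolyvagin systems}, Mem. Amer. Math. Soc. \textbf{168} (2004), no. 799.

\bibitem{Mil2006}
J. S. Milne, \emph{Arithmetic duality theorems}, 2nd edition, BookSurge, Charleston, 2006.

\bibitem{Mit1956}
T. Mitsui, \emph{Generalized prime number theorem}, Jpn. J. Math. \textbf{26} (1956), 1--42.

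\bibitem{OA2026}
OpenAI, \emph{The Selmer converse for elliptic curves at every prime}, preprint, 2026, available at github.com/openai/math.

\bibitem{PS1999}
B. Poonen and M. Stoll, \emph{The Cassels--Tate pairing on polarized abelian varieties}, Ann. of Math. (2) \textbf{150} (1999), 1109--1149.

\bibitem{Sat2014}
K. Sato, \emph{Rational points on diagonal cubic surfaces}, arXiv:1409.8423.

\bibitem{Sel1953}
E. S. Selmer, \emph{Sufficient congruence conditions for the existence of rational points on certain cubic surfaces}, Math. Scand. \textbf{1} (1953), 113--119.

\bibitem{Sko2001}
A. N. Skorobogatov, \emph{Torsors and rational points}, Cambridge University Press, Cambridge, 2001.

\bibitem{SD2001}
H. P. F. Swinnerton-Dyer, \emph{The solubility of diagonal cubic surfaces}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{34} (2001), 891--912.

\bibitem{WZ2026}
H. Wu and L. Zhu, \emph{Rank-two twists of the Fermat cubic with $3$-primary Tate--Shafarevich group $(\bZ/3\bZ)^{2m}$}, arXiv:2611.29541.

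\end{thebibliography}

\end{document}
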